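\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Oscillating return probabilities\\ and Markov groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p(t)$ be the return probability of a continuous-time Markov chain or, more
generally, a standard $p$-function in the sense of Kingman. We prove that
$p(t)\le e^{p(s)-1}$ whenever $s<t$. The inequality is sharp and solves the Markov
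oscillation problem; in particular, Davidson's constant equals $1/e$. We also prove
Kendall's Markov group conjecture, in a stronger form: a positive $C_0$-semigroup on
$\ell^r$, $1\le r<\infty$, has a bounded generator as soon as it is bounded below at one
positive time. Both proofs use a decomposition into levels, as does the
analysis of oscillating heat kernels on ultrametric spaces by Bendikov, Cygan and Woess.
\end{abstract}

{\let\thefootnote\relax\footnotetext{\emph{Mathematics Subject Classification.}
60J27; 60K05, 47D07.

\emph{Key words and phrases.} Return probability, regenerative phenomenon, Markov
oscillation problem, Markov group conjecture, positive semigroup.}}

\section{Introduction}\label{sec:intro}

This paper answers two questions from the 1960s about Markov chains in continuous time.
How far can a return probability rise again after it has fallen? And can the transition
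operators be invertible when the jump rates are unbounded?

The first question is the \emph{Markov oscillation problem}. Given a return probability
$p$, put $M=p(1)$ and $m=\min_{[0,1]}p$. One asks which pairs $(m,M)$ occur. In
particular, one asks for \emph{Davidson's constant} $\nu_0$, the least number such that
each $M>\nu_0$ forces a positive lower bound on $m$ which depends on $M$ alone.
Davidson \cite{Da} and Blackwell and Freedman \cite{BF} found that
$1/e\le\nu_0\le3/4$. The example behind the lower bound led to the conjecture that
always
\begin{equation}\label{eq:conj}
m\ge 1+\log M ,
\end{equation}
so that $\nu_0=1/e$. The upper bound was reduced in a series of papers, among them those
of Bloomfield \cite{Bl}, Griffeath \cite{Gr} and Joshi \cite{Jo}. The best bound known
to us is $\nu_0\le1/2$, due to Dai. See \cite{DR} and Kingman's survey \cite{Ki06}.

The second question is due to Kendall \cite{Ke}, and it is the one from which the first
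arose. The \emph{Markov group conjecture} says that a Markov semigroup on $\ell^1$ which
extends to a group has a bounded generator. Early work on it is by Speakman \cite{Sp} and
Williams \cite{Wi}; see also \cite{Ki83}. The most recent progress known to us is by
Gl\"uck \cite{Gl}, who proved it for chains that decouple into finite systems.

Our approach has a parallel in the paper of Bendikov, Cygan and Woess \cite{BCW} on hierarchical
Laplacians. They write a rescaled on-diagonal heat kernel as a sum over the levels of a
hierarchy. The level with eigenvalue $\lambda_k$ contributes a bump $y^{1/\alpha}e^{-y}$,
evaluated at $y=t\lambda_k$. When the levels are far apart, at most one bump is near its
peak at a given time. The upper envelope of the sum is then the height of a single
bump, which is $1/e$ for $\alpha=1$; see \cite[Sections 3 and 5]{BCW}. This
principle, that all levels together do no better than one, is a useful heuristic for the
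oscillation problem, although we need none of their
theorems. A general chain has no eigenfunction expansion, so the levels have to be found
elsewhere. In the oscillation problem they are the lengths of the excursions. These need
not be far apart, and a concavity argument takes the place of their separation. In the
group problem they are the dyadic time scales on which the diagonal transition
probabilities decay.

\bigskip

\noindent\textbf{Setting and known facts}

\medskip

Let $S$ be a countable set. A \emph{standard transition function} on $S$ is a semigroup of
substochastic matrices $(p_{xy}(t))_{t\ge0}$ with $p_{xx}(t)\to p_{xx}(0)=1$ as $t\to0$.
The \emph{rate} $q_x=-p_{xx}'(0)$ exists in $[0,\infty]$, and $p_{xx}(t)\ge e^{-q_xt}$ when
it is finite. We allow infinite rates and explosions. The operators
\begin{equation}\label{eq:T}
T_tf(y)=\sum_{x\in S}f(x)\,p_{xy}(t)
\end{equation}
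form a strongly continuous semigroup of positive contractions of $\ell^1(S)$.

\begin{definition}\label{def:p}
A \emph{standard $p$-function} is a continuous function $p:[0,\infty)\to[0,1]$ such that
\begin{equation}\label{eq:laplace}
\int_0^\infty e^{-\theta t}p(t)\,dt=
\Bigl(\theta+\int_{(0,\infty]}\bigl(1-e^{-\theta z}\bigr)\,\mu(dz)\Bigr)^{-1},
\qquad\theta>0,
\end{equation}
where $\mu$ is a measure on $(0,\infty]$ with $\int(1\wedge z)\,\mu(dz)<\infty$. We call
$\mu$ the \emph{canonical measure} of $p$ and write $\bar\mu(v)=\mu\bigl((v,\infty]\bigr)$.
\end{definition}

Kingman showed that these are exactly the functions $t\mapsto\Prob(t\in R)$ which tend to
$1$ at $0$, where $R$ is a regenerative phenomenon. In particular, every diagonal entry
$p_{xx}$ of a standard transition function is a standard $p$-function; see
\cite[Chapters 2 and 3]{Ki72}. The oscillation problem is traditionally posed for this
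larger class.

\medskip

The paper is arranged as follows. Section~\ref{sec:renewal} introduces the operator whose
Green function is $p$ and constructs a supersolution for it. In Section~\ref{sec:osc} we
prove that
\[
p(s+h)\le p(s)\,p(h)+\Phi\bigl(p(s)\bigr),\qquad\text{where}\quad
\Phi(v)=\max_{v\le u\le1}(-u\log u).
\]
This implies \eqref{eq:conj} and determines all possible pairs $(m,M)$.
Section~\ref{sec:lazy} contains a smoothing estimate for the powers of a positive matrix.
In Section~\ref{sec:groups} we use it to prove the Markov group conjecture for all
positive semigroups on $\ell^r(S)$, without assuming surjectivity. For transition
functions we obtain the explicit estimate
\[
t\,\sup_xq_x\le16e^4\bigl(2+\log\|T_t^{-1}\|\bigr)^3 .
\]
Sections \ref{sec:lazy} and \ref{sec:groups} can be read independently of Sections
\ref{sec:renewal} and \ref{sec:osc}.

\section{The renewal operator}\label{sec:renewal}

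In this section $p$ is a standard $p$-function whose canonical measure has finite total
mass $q>0$. \emph{Every function of time is extended by $0$ to $[-\infty,0)$.} We write
$f_1*f_2(t)=\int_0^tf_1(t-v)f_2(v)\,dv$.

Take independent random variables $E_n$ and $Z_n$, $n\ge1$, where $E_n$ is exponential
with parameter $q$ and $Z_n$ has law $\mu/q$. Set
\[
a_0=0,\qquad a_n=a_{n-1}+E_n+Z_n,\qquad R=\bigcup_{n\ge0}\,[a_n\,,\,a_n+E_{n+1}).
\]
The intervals $[a_{n-1}+E_n\,,\,a_n)$ are the \emph{gaps} of $R$. Conditioning on $E_1$
and $Z_1$ gives
\[
\Prob(t\in R)=e^{-qt}+\int_0^te^{-q(t-u)}\int\Prob(u-z\in R)\,\mu(dz)\,du .
\]
Hence $t\mapsto\Prob(t\in R)$ is Lipschitz on $[0,\infty)$ and has Laplace transform
\eqref{eq:laplace}, so that it equals $p(t)$.

For $f$ locally Lipschitz on $[0,\infty)$, define the \emph{renewal operator}
\[
\A f(s)=f'(s)+\int\bigl(f(s)-f(s-z)\bigr)\,\mu(dz)\qquad\text{for almost every }s>0 .
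\]
The integral equation above says that $\A p=0$. Finally, for $b\ge0$ let
$D_b=\inf\bigl(R\cap[b,\infty)\bigr)\in[b,\infty]$. We collect the standard identities
that we need.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] If $x\ge b\ge0$, then $p(x)=\E\,p(x-D_b)$.
\item[(b)] If $0\le s\le t$, then
\[
p(t)-p(s)\,p(t-s)=\Prob(s\notin R,\ t\in R)
=\int\mu(dz)\int_{(s-z)_+}^{s}p(x)\,p(t-z-x)\,dx .
\]
\item[(c)] If $f$ is locally Lipschitz on $[0,\infty)$ and $f(0)=0$, then $f=p*\A f$.
Moreover, $\A(p*p)=p$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The set $R$ starts afresh at $D_b$. If $b\in R$, this is the lack of memory of the
exponential law. Otherwise $D_b$ is one of the renewal times $a_n$.

(b) For the same reason, $\Prob(s\in R,\ t\in R)=p(s)p(t-s)$. The expected number of gaps
with left endpoint in $dx$ and length in $dz$ is
\[
\sum_{n\ge0}\E\bigl[q\,e^{-q(x-a_n)};\,a_n\le x\bigr]\,dx\;\frac{\mu(dz)}{q}
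=p(x)\,dx\,\mu(dz).
\]
Such a gap contains $s$ when $s-z<x\le s$, and $R$ starts afresh at $x+z$.

(c) The first identity on $[0,T]$ involves only the values of $f$ on $[0,T]$, so we may
assume that $f$ is eventually constant. Denote Laplace transforms by hats. By
\eqref{eq:laplace}, $\widehat{\A f}=\hat f/\hat p$, and the identity follows. The same
formula applies to $f=p*p$, whose derivative grows at most linearly.
\end{proof}

Now define $\Phi$ on $[0,1]$ by
\begin{equation}\label{eq:Phi}
\Phi(v)=\begin{cases}1/e\,,&0\le v\le1/e\,,\\ -v\log v\,,&1/e\le v\le1\,.\end{cases}
\end{equation}
Thus $\Phi(e^{-y})$ is the running maximum of the bump $ye^{-y}$. The function $\Phi$ is
concave and continuously differentiable, $\Phi(1)=0$, and
\begin{equation}\label{eq:tangent}
\Phi(v)-v\,\Phi'(v)=\max\{v,1/e\}.
\end{equation}

\begin{proposition}\label{pro:super}
For every $s\ge0$,
\[
\int_0^sp(s-v)\,\bar\mu(v)\,\max\{p(v),1/e\}\,dv\le\Phi\bigl(p(s)\bigr).
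\]
\end{proposition}

\begin{proof}
Let $f(s)=\Phi(p(s))$ for $s\ge0$, extended by $0$ as always. It is Lipschitz on
$[0,\infty)$, and $f(0)=0$. Since $\A p=0$, for almost every $s>0$ we have
\[
\A f(s)=\int\Bigl[\Phi\bigl(p(s)\bigr)+\Phi'\bigl(p(s)\bigr)\bigl(p(s-z)-p(s)\bigr)
-f(s-z)\Bigr]\,\mu(dz).
\]
For $z\le s$ the integrand is non-negative, because $\Phi$ lies below its tangents. For
$z>s$ we have $p(s-z)=f(s-z)=0$, so the integrand equals $\max\{p(s),1/e\}$ by
\eqref{eq:tangent}. Therefore $\A f\ge\bar\mu\,\max\{p,1/e\}$. Convolve with $p$ and use
Lemma~\ref{lem:basic}(c).
\end{proof}

\section{Oscillations of a $p$-function}\label{sec:osc}

Lemma~\ref{lem:basic}(b) expresses the amount by which $p$ recovers as an integral over
the gap lengths $z$. These are our levels. If there is only one, say $\mu=q\,\delta_a$,
and if $t=s+a$ with $s\le a$, then the recovery equals $ye^{-y}$ with $y=qs$. In general
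we shall let each level peak at the time most favourable to it, and show that the total
is still no higher than one bump.

\begin{theorem}\label{thm:osc}
Let $p$ be any standard $p$-function. Then for all $s,h\ge0$,
\begin{equation}\label{eq:main}
p(s+h)\le p(s)\,p(h)+\Phi\bigl(p(s)\bigr).
\end{equation}
Consequently
\begin{equation}\label{eq:exp}
p(t)\le e^{p(h)-1}\qquad\text{whenever }\ 0\le h\le t .
\end{equation}
\end{theorem}

\begin{proof}
If $\mu=0$, then $p\equiv1$ and there is nothing to prove. In Steps 1--3 we assume that
$\mu$ is finite and non-zero. Put
\[
g=p*p\qquad\text{and}\qquad G(u)=\max_{0\le w\le u}g(w),\quad u\ge0 .
\]
Both functions are locally Lipschitz and vanish at $0$. After extension by $0$, the
function $G$ is non-decreasing on $[-\infty,\infty)$ and dominates $g$.

\smallskip\noindent
\textbf{Step 1. Truncated convolutions.} We claim that
\begin{equation}\label{eq:window}
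\int_0^up(x)\,p(w-x)\,dx\le G(u)\qquad\text{for all }u\ge0,\ w\in[-\infty,\infty).
\end{equation}
If $w\le u$, the integral equals $g(w)$. If $w>u$, put $b=w-u$. For $x\le u$,
Lemma~\ref{lem:basic}(a) gives $p(w-x)=\E\,p(w-D_b-x)$. Since $w-D_b\le u$, the integral
equals $\E\,g(w-D_b)$, which is at most $G(u)$.

\smallskip\noindent
\textbf{Step 2. The running maximum.} We claim that
\begin{equation}\label{eq:AG}
\A G\le\max\{p,1/e\}\qquad\text{almost everywhere.}
\end{equation}
By Lemma~\ref{lem:basic}(c), it is enough to consider a point $u>0$ at which $g$ and $G$
are differentiable and $\A g(u)=p(u)$.

\smallskip\noindent
\emph{Case 1.} $\;G(u)=g(u)$. Then $G-g$ has a minimum at $u$, so that $G'(u)=g'(u)$.
Also $G(u-z)\ge g(u-z)$ for all $z$. Hence $\A G(u)\le\A g(u)=p(u)$.

\smallskip\noindent
\emph{Case 2.} $\;G(u)>g(u)$. Then $G$ is constant near $u$, and $G(u)=g(w)$ for some
$w\in[0,u)$. Split the integral defining $g(w)$ at $x=(w-z)_+$ and apply
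\eqref{eq:window} to the first part. This gives
\[
g(w)\le G(w-z)+\int_0^{z\wedge w}p(w-v)\,p(v)\,dv .
\]
As $G(w-z)\le G(u-z)$, we obtain
\[
\A G(u)=\int\bigl(g(w)-G(u-z)\bigr)\,\mu(dz)\le\int_0^wp(w-v)\,\bar\mu(v)\,p(v)\,dv .
\]
By Proposition~\ref{pro:super}, the last integral is at most $\Phi(p(w))\le1/e$. This
proves \eqref{eq:AG}.

\smallskip\noindent
\textbf{Step 3. Summation over the levels.} Let $t=s+h$. Fix $z\in(0,\infty]$ and put
$b=(s-z)_+$. The contribution of level $z$ in Lemma~\ref{lem:basic}(b) is
\[
J(z)=\int_b^sp(x)\,p(t-z-x)\,dx .
\]
We apply Lemma~\ref{lem:basic}(a) to the first factor and then use \eqref{eq:window}:
\[
J(z)=\E\int_0^{(s-D_b)_+}p(y)\,p(t-z-D_b-y)\,dy\le\E\,G(s-D_b).
\]
Now $G=p*\A G$ and $s-D_b\le z\wedge s$, so that
\[
\E\,G(s-D_b)=\int_0^{z\wedge s}\E\,p(s-v-D_b)\;\A G(v)\,dv
=\int_0^{z\wedge s}p(s-v)\,\A G(v)\,dv .
\]
The second equality is Lemma~\ref{lem:basic}(a) again, since $s-v\ge b$ in the range of
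integration. Fubini's theorem applies because $\A G$ is locally bounded. Integrating
with respect to $\mu(dz)$, we get
\[
p(s+h)-p(s)\,p(h)\le\int_0^sp(s-v)\,\bar\mu(v)\,\A G(v)\,dv .
\]
By \eqref{eq:AG} and Proposition~\ref{pro:super}, the right hand side is at most
$\Phi(p(s))$. Thus \eqref{eq:main} holds for finite $\mu$.

\smallskip\noindent
\textbf{Step 4. Infinite canonical measures.} Let $p_n$ be the $p$-function constructed in
Section~\ref{sec:renewal} from the restriction of $\mu$ to $(1/n,\infty]$. By
Lemma~\ref{lem:basic}(b), for $\delta>0$ and $t\ge0$,
\[
0\le p_n(t+\delta)-p_n(\delta)\,p_n(t)\le1-p_n(\delta)\le\int(z\wedge\delta)\,\mu(dz).
\]
Hence $|p_n(t+\delta)-p_n(t)|\le\int(z\wedge\delta)\,\mu(dz)$, and the sequence $(p_n)$ is
equicontinuous. Its Laplace transforms converge to that of $p$. Therefore $p_n\to p$
locally uniformly, and \eqref{eq:main} passes to the limit.

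\smallskip

To deduce \eqref{eq:exp}, put $m=p(h)\in[0,1]$. The concave function
$v\mapsto mv+\Phi(v)$ has a stationary point at $v=e^{m-1}$, where its value is
$e^{m-1}$. Now apply \eqref{eq:main} with $s=t-h$.
\end{proof}

\medskip

The extremal example is the classical one; see \cite{Da} and \cite{BF}.

\begin{example}\label{exa:one}
Let $0<m<1$, $a=-\log m$ and $\mu=\delta_a$. Then
\[
p(t)=e^{-t}\quad(0\le t\le a)\qquad\text{and}\qquad
p(a+y)=(m+y)\,e^{-y}\quad(0\le y\le a).
\]
Note that $1-m\le a$. Thus $p$ decreases from $1$ to $m$ on $[0,a]$, and increases from
$m$ to $e^{m-1}$ on $[a\,,\,a+1-m]$.

Finite Markov chains come arbitrarily close to this. Consider the directed cycle
$0\to1\to\dots\to n\to0$, with rate $1$ at $0$ and rate $n/a$ elsewhere. The canonical
measure of $p_{00}$ is a gamma distribution which tends weakly to $\delta_a$ as
$n\to\infty$. As in Step 4, it follows that $p_{00}\to p$ locally uniformly.
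\end{example}

\begin{corollary}\label{cor:diagram}
As $p$ ranges over all standard $p$-functions, the pair
$(m,M)=\bigl(\min_{[0,1]}p\,,\,p(1)\bigr)$ ranges exactly over the set
\[
\bigl\{(m,M)\,:\ 0<m\le1,\ \ m\le M\le e^{m-1}\bigr\}.
\]
In particular $\nu_0=1/e$, both for standard $p$-functions and for Markov chains.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:basic}(b) and Step 4, $p(0)=1$ and $p(t)\ge p(t/n)^n$. Hence $m>0$. The
bound on $M$ is \eqref{eq:exp}. Conversely, the class of standard $p$-functions is
invariant under linear changes of time, so Example~\ref{exa:one} yields every pair in
the set with $m<1$. The pair $(1,1)$ comes from $p\equiv1$. The cycles of that example
give $\nu_0\ge1/e$ for Markov chains.
\end{proof}

\begin{remark}
Since $e^{m-1}-m<1/e$ for $0<m\le1$, a return probability can never rise by as much as
$1/e$. Inequality \eqref{eq:main} also sharpens the elementary bound
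$p(s+h)\le p(s)p(h)+1-p(s)$, because $\Phi(v)\le1-v$.
\end{remark}

\section{Lazy steps of positive matrices}\label{sec:lazy}

If a Markov operator $K$ dominates a positive multiple of the identity, then
$\|K^{n+1}-K^n\|\to0$, because the number of lazy steps fluctuates; compare Foguel and
Weiss \cite{FW}. We need a version in which only some states are lazy and $K$ need not
be a contraction. For this reason we estimate the matrix entries rather than the norm.

For integers $s\ge0$ and $i$, let $b_s(i)$ be the coefficient of $w^i$ in $(1-w/4)^{-s}$.
It vanishes for $i<0$. For $i\ge0$ it is $4^{-i}$ times the number of ways to distribute
$i$ identical objects among $s$ places.

\begin{lemma}\label{lem:binomial}
For every integer $k\ge1$ there is an integer $L\ge k$ such that
\[
|b_s(i+1)-b_s(i)|\le\frac2k\,\bigl(b_s(i+k)+b_s(i-k)\bigr)
\qquad\text{whenever }\ s+i\ge L .
\]
\end{lemma}

\begin{proof}
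The left hand side vanishes if $s=0$ or $i<-1$. So let $s\ge1$, $i\ge-1$ and $n=s+i$.
Whenever $i+l\ge0$,
\[
\rho_l:=\frac{b_s(i+l+1)}{b_s(i+l)}=\frac{n+l}{4(i+1+l)}\,.
\]

\noindent
\emph{Case 1.} $\;i+1\le n/8$. If $n\ge24k$, then $\rho_l\ge3/2$ for all $l$ with
$0\le l<k$ and $i+l\ge0$. Hence
\[
0\le b_s(i+1)-b_s(i)\le b_s(i+1)\le(2/3)^{k-1}\,b_s(i+k)\le\frac2k\,b_s(i+k).
\]

\noindent
\emph{Case 2.} $\;i+1>n/8$. As $n\to\infty$, we have $i\ge k$ and $\rho_l/\rho_0\to1$ for
$|l|\le k$, uniformly in $i$. Thus, for large $n$,
\[
b_s(i+k)+b_s(i-k)\ge\tfrac12\bigl(\rho_0^k+\rho_0^{-k}\bigr)\,b_s(i)
\ge\tfrac k2\,|\rho_0-1|\,b_s(i),
\]
where the last step is Bernoulli's inequality. This is the assertion.
\end{proof}

\medskip

Let $1\le r<\infty$, let $e_x$ be the unit vectors of $\ell^r(S)$, and let $K$ be a bounded
positive operator on $\ell^r(S)$. We identify it with its matrix $K(y,x)=(Ke_x)(y)$.
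Inequalities and absolute values of matrices are understood entrywise. For
$\Lambda\subset S$, we write $\one_\Lambda$ for multiplication by the indicator function
of $\Lambda$.

A path $(x_0,\dots,x_n)$ has \emph{length} $n$ and \emph{weight}
$\prod_{i=1}^nK(x_i,x_{i-1})$. Its \emph{visits} are the indices $i\in\{0,\dots,n\}$ with
$x_i\in\Lambda$. Given $k$ and $L$ as in Lemma~\ref{lem:binomial}, let $B_n(y,x)$ be the
total weight of the paths of length $n$ from $x$ to $y$ which have at most $L$ visits.
Clearly $0\le B_n\le K^n$.

\begin{proposition}\label{pro:lazy}
Suppose that $K(x,x)\ge1/4$ for all $x\in\Lambda$. Then for all $n\ge0$, with negative
powers of $K$ read as $0$,
\begin{align}
|K^{n+1}-K^n|&\le\frac2k\,\bigl(K^{n+k}+K^{n-k}\bigr)+B_n+B_{n+1}\,,\label{eq:smooth}\\
\sum_{i=0}^nB_{n-i}\,\one_\Lambda K^i&\le L\,K^n,\label{eq:last}\\
(n+1-L)\,B_n&\le\sum_{i=0}^nK^{n-i}\,\one_{S\setminus\Lambda}K^i.\label{eq:outside}
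\end{align}
\end{proposition}

\begin{proof}
Write $K=H+\frac14\one_\Lambda$, so that $H\ge0$. Let $H_{l,s}(y,x)$ be the total
$H$-weight of the paths of length $l$ from $x$ to $y$ with exactly $s$ visits. Expand
$(H+\frac14\one_\Lambda)^n$. Each term arises in exactly one way from an $H$-path of some
length $l$, by inserting $n-l$ lazy steps of weight $1/4$ at its visits. If the $H$-path
has $s$ visits, the new path has $s+n-l$. Therefore
\[
K^n=\sum_{l,s\ge0}b_s(n-l)\,H_{l,s}\qquad\text{and}\qquad
B_n=\sum_{l,s\ge0\,:\ s+n-l\le L}b_s(n-l)\,H_{l,s}\,.
\]
Consider the coefficient of $H_{l,s}$ in $K^{n+1}-K^n$, and put $i=n-l$. If $s+i\ge L$, we
bound it by Lemma~\ref{lem:binomial}. If $s+i<L$, we bound it by $b_s(i)+b_s(i+1)$, which
is then the coefficient of $H_{l,s}$ in $B_n+B_{n+1}$. This gives \eqref{eq:smooth}.

On the left of \eqref{eq:last}, a path of length $n$ is counted at index $i$ only if $i$
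is among its last $L$ visits. On the right of \eqref{eq:outside}, a path is counted once
for each index which is not a visit. A path contributing to $B_n$ has at least $n+1-L$
such indices.
\end{proof}

\section{Markov groups}\label{sec:groups}

An operator $T$ is \emph{bounded below} if $\|Tf\|\ge c\,\|f\|$ for some $c>0$ and all $f$.
For a hierarchical Laplacian as in \cite{BCW}, each level carries an eigenfunction. A
semigroup which is bounded below therefore cannot have arbitrarily fast levels. Without
eigenfunctions, we argue by occupation times. Each fast level is occupied only for a
short time, and the sum of these bounds over all levels beyond a given one is controlled
by its first term. On the other hand, a fast state can be remembered only if the faster
levels are occupied for a long time.

\begin{theorem}\label{thm:group}
Let $S$ be countable, let $1\le r<\infty$, and let $(T_t)_{t\ge0}$ be a strongly
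continuous semigroup of positive operators on $\ell^r(S)$. If $T_{t_0}$ is bounded below
for some $t_0>0$, then the generator of $(T_t)$ is bounded.
\end{theorem}

\begin{proof}
We may assume that $t_0=2$. Since $T_2=T_{2-t}T_t$, there are $c,C>0$ with
\[
c\,\|f\|\le\|T_tf\|\le C\,\|f\|\qquad\text{for all }t\in[0,2],\ f\in\ell^r(S).
\]
Fix an integer $k\ge16C/c$, take $L$ from Lemma~\ref{lem:binomial}, and choose $j_0$ with
$2^{j_0}\ge4L$.

\smallskip\noindent
\textbf{Step 1. The levels.} Put $d_x(t)=(T_te_x)(x)$. Then $d_x(t)\to1$ as $t\to0$, and
$d_x(2t)\ge d_x(t)^2$ by positivity. The \emph{level} of $x$ is the least integer $j\ge0$
such that $d_x(2^{-i})>1/2$ for all integers $i>j$. Let $S_j$ be the set of states of
level $j$. These sets partition $S$.

For $j\ge j_0$ we write
\[
N=2^j,\qquad h=2^{-j},\qquad K=T_h\,.
\]
By the definition of the levels,
\begin{equation}\label{eq:diag}
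K(x,x)>\tfrac14\ \text{ on }\ S_0\cup\dots\cup S_j\,,\qquad
K(x,x)\le\tfrac12\ \text{ on }\ S_j\,.
\end{equation}
Thus Proposition~\ref{pro:lazy} applies to every $\Lambda\subset S_0\cup\dots\cup S_j$.

Let $0\le n\le N$ and $0\le\tau\le h$, and note that $(n+k)h+\tau\le2$. We have
$T_{nh+\tau}(K-I)f=(K^{n+1}-K^n)T_\tau f$ and $|T_\tau f|\le T_\tau|f|$. Since
$4C/k\le c/4$, inequality \eqref{eq:smooth} yields
\begin{equation}\label{eq:key}
c\,\|(K-I)f\|\le\frac c4\,\|f\|+\bigl\|(B_n+B_{n+1})\,T_\tau|f|\,\bigr\|
\qquad\text{for all }f\in\ell^r(S).
\end{equation}
We shall use this with three different choices of $\Lambda$.

\smallskip\noindent
\textbf{Step 2. The occupation time of one level.} We claim that for $j\ge j_0$ and
$f\ge0$,
\begin{equation}\label{eq:occupation}
\int_0^1\|\one_{S_j}T_tf\|\,dt\le C_1\,2^{-j/r}\,\|f\|\,,\qquad\text{where }\ C_1=8LC/c\,.
\end{equation}
Take $\Lambda=S_j$. Let $u\ge0$ have finite support in $S_j$, and let $\eta(x)$,
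$x\in S$, be independent uniform random signs. The mean of $\eta\cdot(K-I)(\eta u)$ is the
function $x\mapsto(K(x,x)-1)\,u(x)$. By \eqref{eq:diag} and the convexity of the norm,
some choice of signs gives $\|(K-I)(\eta u)\|\ge\|u\|/2$. Applying \eqref{eq:key} to
$\eta u$ with $\tau=0$, we find that
\begin{equation}\label{eq:escape}
\|(B_n+B_{n+1})\,u\|\ge\frac c4\,\|u\|\,,\qquad0\le n\le N .
\end{equation}
By continuity, this holds for every $u\ge0$ supported in $S_j$.

Now fix $f\ge0$ and $\tau\in[0,h]$. For $0\le i<N$, set
\[
u_i=\one_{S_j}K^iT_\tau f\qquad\text{and}\qquad v_i=(B_{N-i}+B_{N+1-i})\,u_i\,.
\]
By \eqref{eq:last}, $\sum_iv_i\le L\,(K^N+K^{N+1})T_\tau f$. The $v_i$ are non-negative, so
$\sum_i\|v_i\|^r\le\|\sum_iv_i\|^r\le(2LC\|f\|)^r$. Together with \eqref{eq:escape}, this
gives
\[
\sum_{i=0}^{N-1}\|\one_{S_j}T_{ih+\tau}f\|^r\le C_1^r\,\|f\|^r .
\]
Integration over $\tau\in[0,h]$ and H\"older's inequality lead to \eqref{eq:occupation}.

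\smallskip\noindent
\textbf{Step 3. There are only finitely many levels.} Suppose that $x\in S_j$ with
$j\ge j_0$. Take $\Lambda=S_0\cup\dots\cup S_j$. By \eqref{eq:diag},
$\|(K-I)e_x\|\ge1/2$. Hence \eqref{eq:key} with $n=N-2$ shows that
\[
\frac c4\le\|(B_{N-2}+B_{N-1})\,T_\tau e_x\|\,,\qquad0\le\tau\le h .
\]
Since $N-1-L\ge N/2$, it follows from \eqref{eq:outside} that
\[
\frac c4\le\frac{4C}{N}\sum_{i=0}^{N-1}\|\one_{S\setminus\Lambda}T_{ih+\tau}e_x\|\,.
\]
We average over $\tau\in[0,h]$ and apply \eqref{eq:occupation} to each level $l>j$:
\[
\frac c4\le4C\int_0^1\|\one_{S\setminus\Lambda}T_te_x\|\,dt
\le4C\,C_1\sum_{l>j}2^{-l/r}.
\]
The right hand side tends to $0$ as $j\to\infty$. So there is $j_1\ge j_0$ such that $S_j$
is empty for all $j>j_1$.

\smallskip\noindent
\textbf{Step 4. Continuity in norm.} Let $j\ge j_1$ and take $\Lambda=S$, which is now
permitted. Every path of length $n\ge L$ has more than $L$ visits, so that
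$B_L=B_{L+1}=0$. By \eqref{eq:key},
\[
\delta_j:=\|T_{2^{-j}}-I\|\le1/4 .
\]
The identity $T_{2t}-I=2(T_t-I)+(T_t-I)^2$ then gives $\delta_j\ge\frac74\,\delta_{j+1}$,
whence $\sum_j\delta_j<\infty$.

For $a\le2$ and $b\ge0$ we have $\|T_{a+b}-I\|\le\|T_a-I\|+C\,\|T_b-I\|$. Using binary
expansions, we get $\|T_t-I\|\le C\sum_{l>j}\delta_l$ for all dyadic rationals $t<2^{-j}$.
By strong continuity, the same holds for all $t<2^{-j}$. Thus $\|T_t-I\|\to0$ as $t\to0$,
which is equivalent to boundedness of the generator.
\end{proof}

\medskip

We return to transition functions. In the next statement, the implication from (b) to
(c) is the Markov group conjecture.

\begin{corollary}\label{cor:kendall}
For the semigroup \eqref{eq:T} of a standard transition function, the following
statements are equivalent.
\begin{enumerate}
\item[(a)] $T_t$ is bounded below on $\ell^1(S)$ for some $t>0$.
\item[(b)] $T_t$ is invertible on $\ell^1(S)$ for all $t>0$.
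\item[(c)] $q=\sup_xq_x$ is finite.
\end{enumerate}
In this case, for every $t>0$,
\[
\tfrac12\log\|T_t^{-1}\|\le q\,t\le16e^4\bigl(2+\log\|T_t^{-1}\|\bigr)^3 .
\]
\end{corollary}

\begin{proof}
Under (c) we have $\|T_t-I\|\le2(1-e^{-qt})$. So the generator $Q$ is bounded, with
$\|Q\|\le2q$. This gives (b) and the left inequality. Clearly (b) implies (a), and (a)
implies (c) by Theorem~\ref{thm:group}.

For the right inequality, we may assume that $t=1$ and $q>0$. The operator $I+Q/q$ is a
positive contraction, and
\[
T_s=\sum_{n\ge0}e^{-qs}\,\frac{(qs)^n}{n!}\,(I+Q/q)^n .
\]
Differentiation gives $\|QT_s\|\le\E|Y-qs|/s\le\sqrt{q/s}$, where $Y$ is Poisson with mean
$qs$. Let $k=2+\lfloor\log\|T_1^{-1}\|\rfloor\ge2$. From $Q^k=T_1^{-1}(QT_{1/k})^k$ we get
\[
\|Q^k\|\le W^k,\qquad\text{where }\ W=e\sqrt{qk}\,.
\]
Hence the $k$-th derivative of $p_{xx}$ is bounded by $W^k$ on $[0,\infty)$.

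Put $a=k/(eW)$, so that $(aW)^k\le k!$. The Taylor polynomial $P$ of $p_{xx}$ at $0$ of
degree $k-1$ then satisfies $|P|\le2$ on $[0,a]$. By A.\,A.~Markov's inequality, a
polynomial of degree at most $k$ satisfies
$\max_{[0,a]}|P'|\le(2k^2/a)\max_{[0,a]}|P|$. Therefore
\[
q_x=|P'(0)|\le4k^2/a=4e^2k\sqrt{qk}\,.
\]
Taking the supremum over $x$ yields $q\le16e^4k^3$.
\end{proof}

\medskip

A lower bound suffices in Corollary~\ref{cor:kendall}, but surjectivity does not.

\begin{example}\label{exa:onto}
We build a chain on a tree, starting from one absorbing state. Given a state $y$, attach
a directed path of $n$ new states which leads into $y$, each with the same rate
$\lambda\ge q_y+1$. Call its first state $x(y)$. By the law of large numbers, we can
choose $n$ and $\lambda$ so that, with probability at least $0.9$, the passage time from
$x(y)$ to $y$ lies between $1-0.1/(1+q_y)$ and $1$. Repeat this for every new state.

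Each state reaches the root after finitely many jumps, and the rates are unbounded. We
have $p_{x(y)y}(1)\ge0.9\,e^{-0.1}>0.8$, so that $\|T_1e_{x(y)}-e_y\|\le0.4$. The
contraction $V$ of $\ell^1(S)$ given by $Ve_y=e_{x(y)}$ thus satisfies
$\|T_1V-I\|\le0.4$. Hence $T_1V$ is invertible and $T_1$ is surjective.
\end{example}

\begin{remark}
Discreteness of the state space is essential in Theorem~\ref{thm:group}, as the
translation group on $L^r(\mathbb{R})$ shows. It enters through the fact that every state
has a finite level. We do not know the optimal exponent of the logarithm in the upper
bound of Corollary~\ref{cor:kendall}; it lies between $1$ and $3$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BCW} A. Bendikov, W. Cygan and W. Woess, \emph{Oscillating heat kernels on
ultrametric spaces}, arXiv preprint (2016); J. Spectr. Theory \textbf{9} (2019).

\bibitem{BF} D. Blackwell and D. Freedman, \emph{On the local behavior of Markov
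transition probabilities}, Ann. Math. Statist. \textbf{39} (1968).

\bibitem{Bl} P. Bloomfield, \emph{Lower bounds for renewal sequences and $p$-functions},
Z. Wahrsch. Verw. Gebiete \textbf{19} (1971).

\bibitem{DR} Y. L. Dai and E. Renshaw, \emph{The Markov oscillation problem in discrete
time}, J. London Math. Soc. (2) \textbf{61} (2000).

\bibitem{Da} R. Davidson, \emph{Arithmetic and other properties of certain Delphic
semigroups I, II}, Z. Wahrsch. Verw. Gebiete \textbf{10} (1968).

\bibitem{FW} S. R. Foguel and B. Weiss, \emph{On convex power series of a conservative
Markov operator}, Proc. Amer. Math. Soc. \textbf{38} (1973).

\bibitem{Gl} J. Gl\"uck, \emph{On the decoupled Markov group conjecture}, Bull. London
Math. Soc. \textbf{53} (2021).

\bibitem{Gr} D. Griffeath, \emph{The maximal oscillation problem for regenerative
phenomena}, Ann. Probab. \textbf{1} (1973).

\bibitem{Jo} V. M. Joshi, \emph{A new bound for standard $p$-functions}, Ann. Probab.
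\textbf{3} (1975).

\bibitem{Ke} D. G. Kendall, \emph{On Markov groups}, Proc. Fifth Berkeley Symp. Math.
Statist. Probab., Vol. II, Part 2, Univ. California Press, 1967.

\bibitem{Ki72} J. F. C. Kingman, \emph{Regenerative Phenomena}, Wiley, 1972.

\bibitem{Ki83} J. F. C. Kingman, \emph{Three unsolved problems in discrete Markov theory},
in: Probability, Statistics and Analysis, London Math. Soc. Lecture Note Ser.
\textbf{79}, Cambridge Univ. Press, 1983.

\bibitem{Ki06} J. F. C. Kingman, \emph{Progress and problems in the theory of regenerative
phenomena}, Bull. London Math. Soc. \textbf{38} (2006).

\bibitem{Sp} J. M. O. Speakman, \emph{Some problems relating to Markov groups}, Proc.
Fifth Berkeley Symp. Math. Statist. Probab., Vol. II, Part 2, Univ. California Press,
1967.

\bibitem{Wi} D. Williams, \emph{On operator semigroups and Markov groups}, Z. Wahrsch.
Verw. Gebiete \textbf{13} (1969).

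\end{thebibliography}

\end{document}
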